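\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Pinching, pseudoconvexity, and convex hypersurfaces]
{Pinching, pseudoconvexity, and the regularity of convex hypersurfaces in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cS$ be a convex hypersurface in a Riemannian manifold, whose Gauss curvature lies between positive constants $\lambda$ and $\Lambda$ in the barrier sense. Caffarelli's theory locates the singularities of $\cS$ when the ambient curvature is constant. We extend it to arbitrary ambient metrics and all dimensions: no strictly convex function attains a local maximum on the set where $\cS$ fails to be $C^{1,\alpha}$, with $\alpha=\sqrt{\lambda/\Lambda}$. In particular, a closed hypersurface of this kind in a Cartan--Hadamard manifold is everywhere $C^{1,\alpha}$, and is $C^{2,\gamma}$ if its curvature is $C^{\gamma}$.

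We deduce this from a maximum principle for the singular set of any Monge--Amp\`ere type equation satisfying the weak Ma--Trudinger--Wang condition. No cost or generating function is required. Examples show that strict convexity of $\cS$ does not suffice for regularity in a curved space, and that in dimensions three and higher the exponent is optimal up to an absolute factor.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cS$ be a convex hypersurface in a smooth Riemannian manifold $(\cN,g)$ of dimension $n+1\ge3$. Suppose its Gauss curvature, the product of the principal curvatures, lies between two positive constants $\lambda\le\Lambda$. Since no smoothness is assumed, these bounds are imposed through the smooth hypersurfaces which touch $\cS$ from either side. Where must $\cS$ have a H\"older continuous normal? And where must it be twice differentiable, if its curvature is H\"older continuous?

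In a chart, $\cS$ is the graph of a function $u$ satisfying
\begin{equation}\label{MA}
\lambda\, h(x,u,Du)\le \det\big[D^2u-A(x,u,Du)\big]\le\Lambda\, h(x,u,Du),
\end{equation}
where $h>0$ and the matrix $A$ is built from the Christoffel symbols of $g$. Equations of the same form, with other matrices $A$, occur in optimal transportation, geometric optics and conformal geometry.

For Euclidean space, where $A=0$, both questions were answered by Caffarelli \cite{C1} \cite{C2} \cite{C3}. A supporting hyperplane meets $\cS$ either in a single point, or in a convex set none of whose extreme points lie in the interior of $\cS$. Near a point of the first kind $\cS$ is $C^{1,\alpha}$ for some $\alpha>0$, and it is $C^{2,\gamma}$ if the curvature is $C^\gamma$. Pogorelov's examples \cite{P2} show that the second alternative occurs when $n\ge3$. The same theory covers space forms, which are projectively flat. For matrices $A$ derived from a transportation cost, H\"older and Schauder estimates were obtained by Loeper \cite{Lo} and Liu, Trudinger \& Wang \cite{LTW} under the structure condition of Ma, Trudinger \& Wang \cite{MTW}. Figalli, Kim \& McCann \cite{FKM} proved $C^{1,\alpha}$ regularity under its weak form {\bf (A3w)}, and Guillen \& Kitagawa \cite{GK} replaced the cost by a generating function. For recent boundary estimates, again with a cost, see Jiang, Liu, Lu \& Sun \cite{JLLS}.

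In all these works, the cost or generating function provides a solution of $D^2\psi=A(x,\psi,D\psi)$ through each one-jet. These solutions play the part of supporting hyperplanes. For a hypersurface they would be totally geodesic hypersurfaces through every point and in every direction, and such a supply exists only in constant curvature. Smith \cite{Sm} identifies this as an obstacle to carrying Euclidean arguments over to Hadamard manifolds, and Lytchak \& Petrunin \cite{LP} show how unlike their Euclidean counterparts the convex sets of a generic metric are. What has been available for a general matrix $A$ are second derivative estimates for smooth solutions with twice differentiable data, due to Trudinger \& Wang \cite{TW}, Liu \& Trudinger \cite{LT} and Jiang, Trudinger \& Yang \cite{JTY}. In the geometric setting there are the existence theorems of Gerhardt \cite{Ge} and Smith \cite{Sm} for smooth prescribed curvature, and Pogorelov's theory of surfaces \cite{P1}. To our knowledge, both questions above have remained open for $n\ge3$ in variable curvature, even for the boundary of a convex body in a Cartan--Hadamard manifold.

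Our aim is to answer them for every ambient metric. The literal extension of Caffarelli's theorem is false: a convex hypersurface of pinched curvature which contains no geodesic segment can fail to be $C^1$ (Example \ref{E:ridge}). What survives is the absence of extreme points, once it is expressed through functions and applied to the singular set itself. Theorem \ref{T:geometric} asserts that no strictly convex function has a local maximum on the set where $\cS$ fails to be $C^{1,\alpha}$, with $\alpha=\sqrt{\lambda/\Lambda}$. This is a local statement, but it yields global regularity whenever a strictly convex function exists near a closed hypersurface. We derive it from Theorem \ref{T:main}, which holds for every equation \eqref{MA} satisfying {\bf (A3w)}.

The proof compares the values of $u$ at three collinear points. It descends from the method of Ishii \& Lions \cite{IL} and from Caffarelli's use of second differences \cite{C4}. Its closest relative is the three-point maximum principle of Hung, Liu \& Trudinger \cite{HLT}, who use a chord with a movable middle point, a concave profile and a reflected variation to bound the second derivatives of classical solutions when $A=0$ and the right-hand side is Dini continuous. To handle discontinuous data we replace the reflection by a map which also stretches, and to localize we dilate the chord at the rate dictated by a weight of Pogorelov type, as in \cite{P2} \cite{LT}. Condition {\bf (A3w)} enters once, as convexity of $A$ along a segment of covectors, tested on vectors which that segment nearly annihilates. This way of using the condition goes back to Loeper \cite{Lo} and Kim \& McCann \cite{KM}, whose covariant reading of it we adopt.

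Section \ref{S:framework} sets up the equation on a manifold and introduces pseudoconvex functions. Section \ref{S:main} states the results, reduces them to one estimate on chords, and describes two examples. That estimate is proved in Section \ref{S:proofs}, and Section \ref{S:perspective} discusses its scope. Two appendices contain the standard passage from $C^{1,1}$ to $C^{2,\gamma}$ and the computations behind the examples.

\section{Covariant framework}\label{S:framework}

Let $M$ be a manifold of dimension $n\ge2$. In a chart $\Omega\subset\R^n$, a one-jet is a triple $j=(x,t,p)$ with $t$ real and $p$ a covector. We write $j_\psi(x)=(x,\psi(x),D\psi(x))$ and
\[
W[\psi]:=D^2\psi-A(j_\psi).
\]
The symmetric two-tensor $W[\psi]$ is required to be independent of the chart, and $h(j)$ to transform like its determinant. Symmetric matrices are identified with quadratic forms, and $q\cdot D_pA$ stands for $\sum_k q_k\,\partial A/\partial p_k$. Our hypotheses are the following.

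\smallskip\noindent
{\bf (A0)} $A$ is $C^2$, and $h$ is positive and locally $C^\gamma$ for some $0<\gamma<1$.

\noindent
{\bf (A3w)} The function $s\longmapsto A(x,t,p+s\zeta)(\xi,\xi)$ is convex whenever the covector $\zeta$ annihilates the vector $\xi$.

\smallskip\noindent
A change of chart adds to $A$ a term which is linear in $p$, so {\bf (A3w)} does not depend on coordinates.

\begin{definition}\label{D:solution}{\bf (Solutions and singular sets)}
Fix $0<\lambda\le\Lambda$ and set $\alpha:=\sqrt{\lambda/\Lambda}$. A locally Lipschitz function $u$ is a \emph{solution} of \eqref{MA} if, for all $C^2$ functions $\psi$,
\begin{itemize}
\item[(i)] $W[\psi]\ge0$ and $\det W[\psi]\ge\lambda h(j_\psi)$ wherever $\psi$ touches $u$ from above;
\item[(ii)] $\det W[\psi]\le\Lambda h(j_\psi)$ wherever $\psi$ touches $u$ from below and $W[\psi]>0$.
\end{itemize}
Its \emph{singular set} $\Sigma$ is the closed set of points having no neighbourhood on which $u$ is $C^{1,\alpha}$.
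\end{definition}

Solutions are locally semiconvex, by Lemma \ref{L:mollify} below. Their subdifferentials $\partial u(x)$ are therefore non-empty and locally bounded, and have closed graph.

\begin{definition}\label{D:pseudoconvex}{\bf (Pseudoconvex functions)}
Given $\varphi\in C^2(M\times\R)$ and a jet $j=(x,t,p)$, put $q:=D_x\varphi+\varphi_t\,p$ and
\[
H_\varphi(j)(\xi,\xi):=D^2\varphi(V,V)+\varphi_t\,A(j)(\xi,\xi)-q\cdot D_pA(j)(\xi,\xi),
\qquad V:=(\xi,\,p\cdot\xi).
\]
We call $\varphi$ \emph{pseudoconvex at $j$} if $H_\varphi(j)(\xi,\xi)>0$ for all $\xi\ne0$ with $q\cdot\xi=0$.
\end{definition}

The chain rule shows that if $\psi$ is $C^2$ and $\eta(x)=\varphi(x,\psi(x))$, then $D\eta=q$ and
\begin{equation}\label{chain}
D^2\eta-D\eta\cdot D_pA(j_\psi)=H_\varphi(j_\psi)+\varphi_t\,W[\psi].
\end{equation}
Up to the tensor $A_t\eta$, the left-hand side is the linearization of $W$ applied to $\eta$. Hence $H_\varphi$ is a tensor. The notion is a pointwise variant of the barrier conditions used in \cite{TW} \cite{LT} \cite{JTY}.

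\begin{example}[Barriers]\label{E:barrier}
Suppose $A$ is independent of $t$ and $W[v]>0$. For $\varphi=v(x)-t$ we have $q=Dv-p$ and
\[
H_\varphi=W[v]+\big[A(x,p+q)-A(x,p)-q\cdot D_pA(x,p)\big].
\]
By {\bf (A3w)} the bracket is non-negative on the kernel of $q$. Thus $\varphi$ is pseudoconvex at every jet.
\end{example}

\begin{example}[Convex hypersurfaces]\label{E:hypersurface}
By a convex hypersurface $\cS\subset\cN$ we mean a relatively open part of the boundary of a closed, locally geodesically convex set $\cK$ which is the closure of its interior. Locally $\cK$ contains the geodesic cones from its points over a fixed interior ball. So in suitable charts $\cK=\{t\ge u(x)\}$ with $u$ Lipschitz.

Let $f$ be a positive $C^\gamma$ function of a point and a unit normal. We say that $\cS$ has \emph{Gauss curvature between $\lambda f$ and $\Lambda f$} if two conditions hold at points of contact. First, each $C^2$ hypersurface touching $\cS$ from inside $\cK$ has Gauss curvature at least $\lambda f$. Second, each $C^2$ hypersurface touching from outside, with positive definite second fundamental form, has Gauss curvature at most $\Lambda f$.

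Let $\Gamma^1,\dots,\Gamma^n,\Gamma^t$ be the Christoffel symbols of $g$, viewed as quadratic forms. The second fundamental form of a graph $t=\psi(x)$ is a positive multiple of the covariant Hessian of $\psi(x)-t$ on its tangent space. This restricted Hessian is $W[\psi]$, with
\begin{equation}\label{geometric A}
A(x,t,p)(\xi,\xi)=\sum_kp_k\Gamma^k(V,V)-\Gamma^t(V,V),\qquad V=(\xi,\,p\cdot\xi).
\end{equation}
The Gauss curvature equals $\det W[\psi]/h_0(j_\psi)$ for a smooth $h_0>0$. If $\psi$ touches $u$ from above then $W[\psi]\ge0$, for otherwise a tangent geodesic would join two interior points of $\cK$ through a boundary point. So $u$ solves \eqref{MA} with $h=fh_0$.

When $p$ moves along a covector which annihilates $\xi$, the vector $V$ does not change, and \eqref{geometric A} is affine in $p$. Hence {\bf (A3w)} holds for every metric $g$. For the same reason, $q\cdot\xi=0$ implies $q\cdot D_pA(\xi,\xi)=\sum_kq_k\Gamma^k(V,V)$, and then
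\[
H_\varphi(\xi,\xi)=D^2\varphi(V,V)-\sum_k\varphi_k\Gamma^k(V,V)-\varphi_t\Gamma^t(V,V)=\nabla^2\varphi(V,V).
\]
Consequently a \emph{strictly convex} function on $\cN$, meaning a $C^2$ function with $\nabla^2\varphi>0$, is pseudoconvex at every jet.
\end{example}

\section{Main Results and Examples}\label{S:main}

Caffarelli's localization theorem forbids extreme points of contact sets. For a general matrix $A$ there are no contact sets, and we work with $\Sigma$ instead.

\begin{theorem}\label{T:main}{\bf (Singular sets have no pseudoconvex maxima)}
Assume {\bf (A0)} and {\bf (A3w)}, and let $u$ be a solution of \eqref{MA} with singular set $\Sigma$.
\begin{itemize}
\item[(a)] Let $x_0\in\Sigma$, and let $\varphi$ be pseudoconvex at $(x_0,u(x_0),p)$ for each $p\in\partial u(x_0)$. Then the restriction of $x\longmapsto\varphi(x,u(x))$ to $\Sigma$ does not have a local maximum at $x_0$.
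\item[(b)] If $\lambda=\Lambda$, then $u$ is locally $C^{2,\gamma}$ on $M\setminus\Sigma$.
\end{itemize}
\end{theorem}

The exponent can be explained as follows. Take $A=0$ and $h=1$. Consider chords of length $\rho$ with a marked middle point $z$, and suppose the change in slope of $u$ at $z$, divided by $\rho^\alpha$, is maximal on one of them. Displace $z$ by a vector $\xi$. Displace both ends by $J\xi$, where $J$ fixes the directions orthogonal to the chord and multiplies its own direction by $-1/\alpha$. For this ratio the terms involving the profile $\rho^\alpha$ cancel from the second variation. What remains says that $D^2u(z)$ dominates an average of $J^TD^2u\,J$ over the two ends. Taking determinants gives $\Lambda\ge\lambda/\alpha^2$. This is an equality for our choice of $\alpha$, so a slightly more concave profile produces a contradiction. The work in Section \ref{S:proofs} is to keep this small gain in the presence of $A$ and of a weight.

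\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose the maximum in (a) exists, and work in a chart. By compactness of $\partial u(x_0)$ and of the unit sphere, there are $c_0,C_0>0$ with
\begin{equation}\label{uniform}
H_\varphi(j)(\xi,\xi)\ge c_0|\xi|^2-C_0(q\cdot\xi)^2\qquad\text{for all }\xi,
\end{equation}
at each of the jets $j=(x_0,u(x_0),p)$ with $p\in\partial u(x_0)$. Subtracting a small multiple of $|x-x_0|^2$ from $\varphi$ makes the maximum strict, and preserves \eqref{uniform} with a smaller $c_0$. Decreasing $c_0$ again, \eqref{uniform} holds at all jets $(x,u(x),p)$ with $p\in\partial u(x)$ and $x\in\overline U$, where $U$ is a small ball centred at $x_0$.

Add a constant to $\varphi$ so that $\eta(x):=\varphi(x,u(x))$ is positive at $x_0$ and negative on $\Sigma\cap\partial U$. Multiply $\varphi$ by a positive constant so that $\eta\le1$ on $\overline U$; this only changes $c_0$ and $C_0$. The compact set $\partial U\cap\{\eta\ge0\}$ misses $\Sigma$, so Theorem \ref{T:chord} below applies. It gives
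\[
u(z+e)+u(z-e)-2u(z)\le C|e|^{1+\alpha}
\]
for $z$ near $x_0$ and $e$ small. Combined with semiconvexity, this yields $|u(z+e)-u(z)-p\cdot e|\le C|e|^{1+\alpha}$ for $p\in\partial u(z)$. Hence $u$ is $C^{1,\alpha}$ near $x_0$, which contradicts $x_0\in\Sigma$.

In case (b) we have $\alpha=1$, so $u$ is locally $C^{1,1}$ off $\Sigma$. Appendix \ref{S:Schauder} recalls why this implies $C^{2,\gamma}$ regularity.
\end{proof}

\begin{theorem}\label{T:geometric}{\bf (Convex hypersurfaces of pinched Gauss curvature)}
Let $\cS$ be a convex hypersurface in a smooth Riemannian manifold $\cN$, with Gauss curvature between $\lambda f$ and $\Lambda f$. Let $\Sigma\subset\cS$ be the set of points near which $\cS$ is not $C^{1,\alpha}$, where $\alpha=\sqrt{\lambda/\Lambda}$.
\begin{itemize}
\item[(a)] No strictly convex function on an open subset of $\cN$ attains a local maximum on $\Sigma$. If $\lambda=\Lambda$, then $\cS\setminus\Sigma$ is $C^{2,\gamma}$.
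\item[(b)] If $\cS$ is compact and some neighbourhood of it carries a strictly convex function, then $\Sigma$ is empty. This applies to the boundary of any convex body in a Cartan--Hadamard manifold, or in a complete non-compact manifold of positive sectional curvature.
\item[(c)] If $\cN$ is a Cartan--Hadamard manifold and $O$ is a relatively compact open subset of $\cS$, then $\Sigma\cap O$ lies in the closed convex hull of $\Sigma\cap\partial O$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) is Theorem \ref{T:main} applied to Example \ref{E:hypersurface}. In (b), a non-empty $\Sigma$ would be compact, and the function would attain a maximum on it. In a Cartan--Hadamard manifold the squared distance from a point $o$ is strictly convex. In the positively curved case a smooth strictly convex exhaustion was constructed by Greene \& Wu \cite{GW1}.

For (c), let $Z$ denote the hull. If $Z$ is empty, maximize $\dist^2(\cdot,o)$ over $\Sigma\cap\overline O$. Otherwise suppose a point of $\Sigma\cap O$ lies outside $Z$. For small $\epsilon>0$, the function $\dist(\cdot,Z)+\epsilon\dist^2(\cdot,o)$ is larger there than anywhere on $\Sigma\cap\partial O$. This function is continuous and strictly convex in the sense of \cite{GW2}, where it is shown that such functions are uniform limits of smooth strictly convex ones. A close enough approximation contradicts (a).
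\end{proof}

\begin{corollary}\label{C:barrier}{\bf (Regularity beneath a barrier)}
Assume {\bf (A0)} and {\bf (A3w)}, with $A$ independent of $t$. Let $u$ solve \eqref{MA}, and let $v\in C^2(M)$ satisfy $W[v]>0$. If $\{u<v\}$ is relatively compact in $M$, then $u$ is locally $C^{1,\alpha}$ on this set, and locally $C^{2,\gamma}$ there if $\lambda=\Lambda$.
\end{corollary}

\begin{proof}
Otherwise $v-u$ attains a positive maximum on $\Sigma$, contrary to Theorem \ref{T:main} and Example \ref{E:barrier}.
\end{proof}

\begin{example}[Closed manifolds]
On a closed Riemannian manifold $(M,g)$, take $W[u]=g+\nabla^2u$. Here $A$ is affine in $p$, and any large constant serves as $v$. Thus every solution of
\[
\lambda\le\det(g+\nabla^2u)/\det g\le\Lambda
\]
belongs to $C^{1,\alpha}(M)$, and it belongs to $C^{2,\gamma}(M)$ if the determinant is prescribed by a positive $C^\gamma$ function. No condition on the curvature of $g$ is needed. This equation was solved for smooth data by Delano\"e \cite{De}. The Schauder estimate for its complex analogue on K\"ahler manifolds was obtained recently by Li, Wang \& Zheng \cite{LWZ}.
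\end{example}

\begin{remark}[The Euclidean case]
Suppose $A=0$ and an affine function $\ell$ supports $u$ only at $x_0$. On a small ball, apply Corollary \ref{C:barrier} with $v=\ell+\epsilon(1+|x-x_0|^2)$. This recovers Caffarelli's $C^{1,\alpha}$ and $C^{2,\gamma}$ theorems.
\end{remark}

\begin{remark}[Removable singularities]
In any chart, $\varphi=|x-x_0|^2$ is pseudoconvex at all jets with $x$ near $x_0$ and $(t,p)$ bounded. So if $x_0\in\Sigma$, then $\Sigma$ meets every small sphere centred at $x_0$. Closed sets of zero length are therefore removable for \eqref{MA}, in the sense that a solution which is locally $C^{1,\alpha}$ off such a set is locally $C^{1,\alpha}$ everywhere.
\end{remark}

The next two examples are verified in Appendix \ref{S:examples}.

\begin{example}[Strict convexity is not enough]\label{E:ridge}
Near the origin of $\R^2\times\R^2\times\R$, with coordinates $(x,y,t)$, consider
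\[
g=dt^2+|dx|^2+|dy|^2-2t\,\vartheta^2,\qquad\vartheta:=dx_2+x_1dx_1.
\]
The graph of $u=|y|+|y|^{3/2}(1+x_1^2)$ is a convex hypersurface whose Gauss curvature lies between positive constants. It contains no geodesic segment, yet it is not $C^1$. The function $u$ is a Euclidean example of Caffarelli \cite{C5}. The metric is chosen so that the straight lines in its ridge are no longer geodesics.
\end{example}

\begin{example}[The size of the exponent]\label{E:exponent}
There is an absolute constant $C$ with the following property. For each $n\ge3$ and $0<\kappa\le1/2$, there is a strictly convex solution of $\kappa^2/C\le\det D^2u\le C$ on $\R^n$ which equals a positive multiple of $|x_1|^{1+\kappa}$ on the first axis. So for $n\ge3$, the exponent in Corollary \ref{C:barrier} cannot be raised above $C\sqrt{\lambda/\Lambda}$. The construction uses weighted homogeneity, as in Wang \cite{Wa}.
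\end{example}

\section{Proof of Main Results}\label{S:proofs}

Throughout this section we work in a chart $\Omega$, assume {\bf (A0)} and {\bf (A3w)}, and fix a solution $u$ of \eqref{MA}.

\begin{lemma}\label{L:mollify}{\bf (Mollifying a subsolution)}
The function $u$ is locally semiconvex. Suppose it is differentiable at $x$, let $u^\epsilon$ be its standard mollifications, and let $x_\epsilon\to x$ as $\epsilon\to0$. Then $Du^\epsilon(x_\epsilon)\to Du(x)$, and there are matrices $W_\epsilon>0$ such that
\[
D^2u^\epsilon(x_\epsilon)-W_\epsilon\longrightarrow A(j_u(x)),\qquad
\liminf_{\epsilon\to0}\det W_\epsilon\ge\lambda h(j_u(x)).
\]
\end{lemma}

\begin{proof}
If $\psi$ touches $u$ from above, its gradient at the contact point is bounded by the local Lipschitz constant of $u$. Then $D^2\psi\ge-CI$ there, by Definition \ref{D:solution}(i). So $u+C|x|^2/2$ is convex in the viscosity sense, and hence convex.

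By Aleksandrov's theorem, $u$ has a second order expansion almost everywhere. At such points (i) gives $W[u]>0$ and $\det W[u]\ge\lambda h(j_u)$. The singular part of the measure $D^2u$ is non-negative. Let $W_\epsilon$ be the mollification, evaluated at $x_\epsilon$, of $W[u]$ plus this singular part. Semiconvexity implies $j_u(x')\to j_u(x)$ as $x'\to x$ through points of differentiability. The assertions follow from this and the concavity of $\det^{1/n}$.
\end{proof}

A \emph{chord} consists of a middle point $z$, a unit vector $\nu$, and lengths $\ell_0,\ell_1>0$. Its ends are $x=z-\ell_0\nu$ and $y=z+\ell_1\nu$. We write
\[
\rho:=\ell_0+\ell_1,\qquad P:=\ell_0\ell_1,\qquad
\Delta:=\frac{u(x)-u(z)}{\ell_0}+\frac{u(y)-u(z)}{\ell_1}.
\]

\begin{theorem}\label{T:chord}{\bf (Chord estimate)}
Let $U\subset\subset U'\subset\subset\Omega$ be concentric balls, with radii differing by $\rho_0$. Let $\varphi\in C^2(\Omega\times\R)$ satisfy \eqref{uniform} at all jets $(x,u(x),p)$ with $x\in\overline U$ and $p\in\partial u(x)$. Suppose $\eta(x):=\varphi(x,u(x))\le1$ on $\overline U$, and $u$ is $C^{1,\alpha}$ near $\partial U\cap\{\eta\ge0\}$. Then there are constants $\beta$ and $K$ such that
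\[
\Delta\le\big(K\rho/\eta(z)^\beta\big)^\alpha
\]
for every chord with $z\in\overline U$, $\eta(z)>0$ and $\rho\le\rho_0$.
\end{theorem}

The proof occupies the rest of this section. Call the chords in the statement \emph{admissible}.

\subsection*{The profile and the constants}
Fix $L\ge1$ such that $u$ is $(L/2)$-Lipschitz on $\overline{U'}$. Then $\Delta\le L$. All jets considered below lie in the compact convex set $\cJ$ defined by $x\in\overline{U'}$, $|t|\le\sup_{U'}|u|$ and $|p|\le L$. Put $\theta=\gamma$ if $\alpha=1$, and $\theta=\min\{\gamma,1/\alpha-1\}$ otherwise. Choose $C_h$ so that
\begin{equation}\label{h ratio}
h(j)\le(1+C_hT^\theta)\,h(j')\qquad\text{for }j,j'\in\cJ\text{ with }|j-j'|\le3T\le3L,
\end{equation}
and set $B:=2C_h+6$. Define a smooth increasing bijection $\omega$ of $(0,\infty)$ by
\[
\omega^{-1}(T)=\big[T\exp(BT^\theta/\theta)\big]^{1/\alpha}.
\]
Then $\omega(r)\le r^\alpha$. At $T=\omega(r)$, the logarithmic derivative of $\omega$ is
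\begin{equation}\label{a}
a:=\frac{r\omega'(r)}{\omega(r)}=\frac{\alpha}{1+BT^\theta}.
\end{equation}

We shall first fix $\beta\ge2$ large, and then take $K$ large. The letter $C$ denotes constants which depend on the data above, but not on $\beta$, $K$ or the chord. The symbol $o(1)$ denotes quantities which tend to zero as $K\to\infty$ with $\beta$ fixed, uniformly in the chord. For $T\le L$ we have $\omega^{-1}(T)\le CT^{1/\alpha}$ and $1/C\le a\le1$.

It suffices to show that
\[
G:=\frac P\rho\Big[\Delta-\omega\big(K\rho/\eta(z)^\beta\big)\Big]
\]
is non-positive on admissible chords. Suppose instead that $\delta:=\sup G>0$.

\begin{lemma}\label{L:extremal}{\bf (An extremal chord)}
For large $K$, the supremum $\delta$ is attained at a chord with $z\in U$ and $\rho<\rho_0$. Write $\eta=\eta(z)$ and $T=\omega(K\rho/\eta^\beta)$ for this chord. Then $T\le L$ and
\begin{equation}\label{small}
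\rho/\eta^2=o(1)\,T^{1/\alpha}=o(1)\,T.
\end{equation}
The function $u$ is differentiable at both ends, and its gradients there satisfy
\begin{equation}\label{jump}
p_y-p_x=\sigma\nu,\qquad\sigma:=(1+a)T.
\end{equation}
Moreover $0<\Delta\le3T$.
\end{lemma}

\begin{proof}
On chords with $G\ge\delta/2$ we have $T<\Delta\le L$. It follows that $\ell_0,\ell_1\ge P/\rho\ge\delta/(2L)$ and
\[
K\rho=\eta^\beta\omega^{-1}(T)\le C\eta^\beta T^{1/\alpha}.
\]
So $\eta$ is bounded below on these chords. They form a compact set, and $\delta$ is attained. Since $\eta\le1$ and $\beta\ge2$, the same inequality gives \eqref{small}, and $\rho<\rho_0$ for large $K$. If $z\in\partial U$, the hypothesis gives $\Delta\le C\rho^\alpha$, whereas $T\ge(K\rho)^\alpha/C$. For large $K$ this contradicts $T<\Delta$.

Now fix $z$ and $s=\ell_0/\rho$, and vary $e=\rho\nu$ in
\[
G=(1-s)\,u(z-se)+s\,u(z+(1-s)e)-u(z)-s(1-s)\,|e|\,\omega(K|e|/\eta^\beta).
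\]
The first two terms are semiconvex in $e$, and their sum is touched from above by a smooth function. So each is differentiable at the maximum. Differentiating in $e$ gives \eqref{jump}. Finally, semiconvexity yields $\Delta\le(p_y-p_x)\cdot\nu+C\rho\le3T$.
\end{proof}

\subsection*{A test function built from the ends}
We now let the extremal chord follow its middle point. Given covectors $k$ and $m$, define for $\zeta$ near $z$
\[
\ell_0(\zeta)=\ell_0+(\ell_0k+m)\cdot(\zeta-z),\qquad
\ell_1(\zeta)=\ell_1+(\ell_1k-m)\cdot(\zeta-z),
\]
and $\rho(\zeta)=\ell_0(\zeta)+\ell_1(\zeta)$. Thus $k$ dilates the chord, while $m$ slides it through its middle point. The ends $X(\zeta)=\zeta-\ell_0(\zeta)\nu$ and $Y(\zeta)=\zeta+\ell_1(\zeta)\nu$ are affine in $\zeta$, with linear parts
\[
J_0=I-\nu\otimes(m+\ell_0k),\qquad J_1=I-\nu\otimes(m-\ell_1k).
\]
Consider the $C^2$ function
\begin{multline*}
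\Phi(\zeta,v_0,v_1,w):=\ell_1(\zeta)v_0+\ell_0(\zeta)v_1-\rho(\zeta)(w+\delta)\\
-\ell_0(\zeta)\ell_1(\zeta)\,\omega\big(K\rho(\zeta)/\varphi(\zeta,w)^\beta\big).
\end{multline*}
At $(\zeta,u(X(\zeta)),u(Y(\zeta)),u(\zeta))$ it equals $\rho(G-\delta)$, evaluated on the displaced chord. This is non-positive, and vanishes at $\zeta=z$. At that base point $\Phi_w=-\rho\mu$, where
\begin{equation}\label{mu}
\mu:=1-\frac P\rho\,\frac{aT\beta\varphi_t}{\eta}=1+o(1)\,T
\end{equation}
by \eqref{small}. The implicit function theorem provides a $C^2$ function $\Theta$ such that, locally, $\Phi=0$ exactly when $w=\Theta(\zeta,v_0,v_1)$, and $\Phi\le0$ exactly when $w\ge\Theta$. At the base point,
\begin{equation}\label{weights}
\Theta_{v_0}=\frac{\ell_1}{\rho\mu},\qquad\Theta_{v_1}=\frac{\ell_0}{\rho\mu}.
\end{equation}
Therefore
\[
w(\zeta):=\Theta\big(\zeta,u(X(\zeta)),u(Y(\zeta))\big)
\]
touches $u$ from below at $z$. It is differentiable there, so $p:=Dw(z)$ lies in $\partial u(z)$.

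To compute $p$, differentiate $\Phi=0$. The derivatives of $\ell_0(\zeta)$ and $\ell_1(\zeta)$ multiply the partial derivatives of $\rho(G-\delta)$ with respect to $\ell_0$ and $\ell_1$, which vanish at the maximum. What remains is
\begin{equation}\label{p}
\ell_1p_x+\ell_0p_y-\rho p=-PaT\beta q/\eta,\qquad q=D_x\varphi+\varphi_t\,p.
\end{equation}
Since $\mu\ne0$, this determines $p$, independently of $k$ and $m$.

Let $j_x$, $j_y$, $j_z$ be the jets over $x$, $y$, $z$ with the values of $u$ and the covectors $p_x$, $p_y$, $p$. Let $A_x$, $A_y$, $A_z$ be the values of $A$ at these jets. We now choose
\begin{equation}\label{km}
k:=\frac{\beta q}{\eta},\qquad
m:=2\,\frac{\sigma\nu+aT(\ell_1-\ell_0)k-\rho A_z\nu}{2aT(1+\tau)-\rho A_z(\nu,\nu)},\qquad
\tau:=\frac14\Big(\frac TL\Big)^\theta.
\end{equation}
By \eqref{small},
\begin{equation}\label{small k}
\rho+\rho|k|+\rho|k|^2=o(1)\,T.
\end{equation}
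In particular the denominator in \eqref{km} lies between $aT$ and $3T$, and $|m|\le C$. From \eqref{jump} and \eqref{p},
\begin{equation}\label{gradients}
p_x-p=-\frac{\ell_0}\rho\,\sigma\nu-\frac P\rho\,aTk,\qquad
p_y-p=\frac{\ell_1}\rho\,\sigma\nu-\frac P\rho\,aTk.
\end{equation}
So $|j_x-j_z|\le3T$ and $|j_y-j_z|\le3T$ for large $K$. Below we abbreviate $k_\xi=k\cdot\xi$ and $m_\xi=m\cdot\xi$.

\begin{lemma}\label{L:second}{\bf (Second variation)}
In the definition of $w$, replace $u$ near $x$ and $y$ by $C^2$ functions with jets $j_x$, $j_y$ and Hessians $A_x+W_x$, $A_y+W_y$. Then
\begin{equation}\label{second}
\rho\mu\,W[w](z)=\ell_1J_0^TW_xJ_0+\ell_0J_1^TW_yJ_1+E,
\end{equation}
where
\begin{align*}
E(\xi,\xi)={}&\cA(\xi)+2\sigma(\nu\cdot\xi)m_\xi+2aT(\ell_1-\ell_0)k_\xi m_\xi-2aTm_\xi^2\\
&+PaT\Big[\Big(1-\frac1\beta\Big)k_\xi^2+\frac\beta\eta H_\varphi(j_z)(\xi,\xi)+k\cdot D_pA(j_z)(\xi,\xi)\Big],\\
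\cA(\xi):={}&\ell_1A_x(J_0\xi,J_0\xi)+\ell_0A_y(J_1\xi,J_1\xi)-\rho A_z(\xi,\xi).
\end{align*}
\end{lemma}

\begin{proof}
Differentiate $\Phi=0$ twice along the line through $z$ with velocity $\xi$, and denote derivatives at $z$ by primes. We have $\rho'=k_\xi\rho$ and
\[
\ell_0'\ell_1-\ell_1'\ell_0=\rho m_\xi,\qquad
\ell_0'\ell_1'=Pk_\xi^2+(\ell_1-\ell_0)k_\xi m_\xi-m_\xi^2.
\]
Put $\eta(\zeta)=\varphi(\zeta,w(\zeta))$ for the moment. The choice of $k$ gives $\beta\eta'/\eta=k_\xi$, so the argument of $\omega$ is stationary. Hence $T'=0$ and
\[
T''=aT\big(\log\rho-\beta\log\eta\big)''=-aT\Big[\Big(1-\frac1\beta\Big)k_\xi^2+\frac{\beta\eta''}\eta\Big].
\]
The terms of $(\ell_1v_0+\ell_0v_1-\rho w)''$ which involve gradients are, by \eqref{gradients},
\begin{multline*}
2\ell_1'\,p_x\cdot(\xi-\ell_0'\nu)+2\ell_0'\,p_y\cdot(\xi+\ell_1'\nu)-2\rho'\,p\cdot\xi\\
=2\sigma(\nu\cdot\xi)m_\xi-2PaTk_\xi^2+2\sigma\ell_0'\ell_1'.
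\end{multline*}
Also $(PT)''=2T\ell_0'\ell_1'+PT''$ and $\sigma-T=aT$. Collecting terms,
\begin{align*}
\rho D^2w(\xi,\xi)={}&\ell_1(A_x+W_x)(J_0\xi,J_0\xi)+\ell_0(A_y+W_y)(J_1\xi,J_1\xi)\\
&+2\sigma(\nu\cdot\xi)m_\xi+2aT(\ell_1-\ell_0)k_\xi m_\xi-2aTm_\xi^2-PT''.
\end{align*}
Now express $\eta''$ by \eqref{chain}, subtract $\rho A_z$, and move the term containing $\varphi_tW[w]$ to the left. By \eqref{mu}, the result is \eqref{second}.
\end{proof}

\begin{lemma}\label{L:positive}{\bf (The remainder is positive)}
If $\beta$ is large, and $K$ is then taken large, the form $E$ is positive definite.
\end{lemma}

\begin{proof}
Put $\bar\xi=\xi-m_\xi\nu$. Then $|\bar\xi|\le C|\xi|$, $J_0\xi=\bar\xi-\ell_0k_\xi\nu$ and $J_1\xi=\bar\xi+\ell_1k_\xi\nu$. Solving \eqref{km} for $\sigma\nu$ shows that
\begin{equation}\label{nearly null}
|\nu\cdot\bar\xi|\le C\big(|m_\xi|+\rho|k_\xi|+\rho|\xi|/T\big).
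\end{equation}
By \eqref{p}, the mean of the jets at the two ends is
\begin{equation}\label{mean jet}
\bar\jmath:=\frac{\ell_1j_x+\ell_0j_y}\rho=j_z+\frac P\rho\,(0,\,\Delta,\,-aTk).
\end{equation}
Split $\cA=\cA_1+\cA_2+\cA_3+\cA_4$, where
\begin{align*}
\cA_1&=\rho\big[A_z(\bar\xi,\bar\xi)-A_z(\xi,\xi)\big],\\
\cA_2&=2Pk_\xi(A_y-A_x)(\bar\xi,\nu)+Pk_\xi^2(\ell_0A_x+\ell_1A_y)(\nu,\nu),\\
\cA_3&=\rho\big[A(\bar\jmath)-A_z\big](\bar\xi,\bar\xi),\\
\cA_4&=\big[\ell_1A_x+\ell_0A_y-\rho A(\bar\jmath)\big](\bar\xi,\bar\xi).
\end{align*}

We have $\cA_1=-2\rho m_\xi A_z(\nu,\xi)+\rho m_\xi^2A_z(\nu,\nu)$. The covector $m$ was chosen so that
\begin{equation}\label{gain}
\cA_1+2\sigma(\nu\cdot\xi)m_\xi+2aT(\ell_1-\ell_0)k_\xi m_\xi-2aTm_\xi^2=2a\tau Tm_\xi^2\ge T^3m_\xi^2/C.
\end{equation}
The last inequality uses $T\le L$ and $\theta\le2$. Since $|A_y-A_x|\le CT$,
\[
\cA_2\ge-CPT|k_\xi||\xi|-o(1)PTk_\xi^2.
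\]

Next, Taylor's formula, \eqref{mean jet}, \eqref{small k} and $\Delta\le3T$ give
\[
\big|\rho[A(\bar\jmath)-A_z]+PaT\,k\cdot D_pA(j_z)\big|\le CPT.
\]
Replacing $\bar\xi$ by $\xi$ in the form $k\cdot D_pA(j_z)$ costs at most $C|k||m_\xi||\xi|$. Since $P|k|^2\le\rho^2|k|^2=o(1)T^2$, we obtain
\begin{align*}
\cA_3+PaT\,k\cdot D_pA(j_z)(\xi,\xi)&\ge-CPT|\xi|^2-CPT|k||m_\xi||\xi|\\
&\ge-CPT|\xi|^2-o(1)T^3m_\xi^2.
\end{align*}

It remains to treat $\cA_4$. The matrix in brackets is $P/(2\rho)$ times an average, over the segment from $j_x$ to $j_y$, of the second derivative of $A$ in the direction
\[
j_y-j_x=\big(\rho\nu,\;u(y)-u(x),\;\sigma\nu\big).
\]
This second derivative differs from $\sigma^2\partial_\nu^2A$ by at most $C\rho T$, where $\partial_\nu$ differentiates in $p$ along $\nu$. Applying {\bf (A3w)} to the component of $\bar\xi$ orthogonal to $\nu$ gives
\[
\partial_\nu^2A(\bar\xi,\bar\xi)\ge-C|\bar\xi|\,|\nu\cdot\bar\xi|.
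\]
Using \eqref{nearly null}, $T\le L$ and $P/\rho\le\sqrt P$, we find for any $0<\epsilon<1$ that
\begin{align*}
\cA_4&\ge-C\sqrt P\,T^2|m_\xi||\xi|-CPT\big(|k_\xi||\xi|+|\xi|^2\big)\\
&\ge-\epsilon T^3m_\xi^2-\frac C\epsilon\,PT\big(|k_\xi||\xi|+|\xi|^2\big).
\end{align*}

Fix $\epsilon$, independently of $\beta$ and $K$, so small that \eqref{gain} absorbs the negative multiples of $T^3m_\xi^2$. Since $p\in\partial u(z)$, inequality \eqref{uniform} holds at $j_z$. With $q\cdot\xi=\eta k_\xi/\beta$ and $\eta\le1$, it gives
\[
\frac\beta\eta H_\varphi(j_z)(\xi,\xi)\ge\beta c_0|\xi|^2-\frac{C_0}\beta k_\xi^2.
\]
Altogether,
\[
\frac{E(\xi,\xi)}{PT}\ge\Big[a\Big(1-\frac{1+C_0}\beta\Big)-o(1)\Big]k_\xi^2-C|k_\xi||\xi|+(a\beta c_0-C)|\xi|^2.
\]
Here $a\ge1/C$, and $C$ does not depend on $\beta$. The lemma follows.
\end{proof}

\begin{lemma}\label{L:stretch}{\bf (The ends move faster than the middle)}
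For large $K$ and $i=0,1$,
\[
\alpha\,|\det J_i|\ge1+(C_h+2)T^\theta.
\]
\end{lemma}

\begin{proof}
Put $\epsilon:=\rho A_z(\nu,\nu)/(2T)$. Then $|\epsilon|=o(1)T^{1/\alpha-1}$ by \eqref{small}. From \eqref{km} and \eqref{small k},
\[
-\det J_i=m\cdot\nu-1+o(1)T=\frac{1-a\tau-\epsilon}{a+a\tau-\epsilon}+o(1)T.
\]
Deleting $\epsilon$ changes the fraction by at most $C|\epsilon|\,|1-a-2a\tau|$. This is $o(1)T^\theta$ in both cases: for $\alpha<1$ because $\theta\le1/\alpha-1$, and for $\alpha=1$ because $1-a\le BT^\theta$ and $\tau\le T^\theta$. Since $\tau\le\min\{1,T^\theta\}/4$, formula \eqref{a} gives
\[
\alpha\,\frac{1-a\tau}{a+a\tau}\ge(1-2\tau)(1+BT^\theta)\ge1+\frac{B-1}2\,T^\theta.
\]
As $(B-2)/2=C_h+2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:chord}]
Fix $\beta$ and $K$ so that the preceding lemmas hold and $\mu^n\le1+T^\theta$. Let
\[
w^\epsilon(\zeta):=\Theta\big(\zeta,u^\epsilon(X(\zeta)),u^\epsilon(Y(\zeta))\big).
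\]
These $C^2$ functions converge uniformly to $w$ near $z$, and $u-w+|\zeta-z|^4$ has a strict local minimum at $z$. So there are constants $c_\epsilon\to0$ such that $\psi_\epsilon:=w^\epsilon-|\zeta-z|^4+c_\epsilon$ touches $u$ from below at points $z_\epsilon\to z$. By Lemma \ref{L:mollify}, the jets of $\psi_\epsilon$ at $z_\epsilon$ converge to $j_z$.

The Hessian of $w^\epsilon$ is $\Theta_{v_0}J_0^TD^2u^\epsilon J_0+\Theta_{v_1}J_1^TD^2u^\epsilon J_1$, plus a continuous function of $\zeta$ and of the jets of $u^\epsilon$ at the two ends. Let $W_{x,\epsilon}$ and $W_{y,\epsilon}$ be the matrices which Lemma \ref{L:mollify} provides at $X(z_\epsilon)$ and $Y(z_\epsilon)$. Lemma \ref{L:second}, with $W_x=W_y=0$, identifies the limit of the remaining terms:
\[
W[\psi_\epsilon](z_\epsilon)-\Theta_{v_0}J_0^TW_{x,\epsilon}J_0-\Theta_{v_1}J_1^TW_{y,\epsilon}J_1\longrightarrow\frac E{\rho\mu}>0.
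\]
The coefficients $\Theta_{v_0}$ and $\Theta_{v_1}$, evaluated along this sequence, tend to the values \eqref{weights}, whose sum is $1/\mu$. So $W[\psi_\epsilon](z_\epsilon)>0$ for small $\epsilon$, and Definition \ref{D:solution}(ii) applies. Minkowski's determinant inequality gives, in the limit,
\[
\Lambda h(j_z)\ge\mu^{-n}\,\min_i(\det J_i)^2\;\lambda\min\{h(j_x),h(j_y)\}.
\]
Now use $\lambda=\alpha^2\Lambda$, \eqref{h ratio} and Lemma \ref{L:stretch} to get
\[
(1+T^\theta)(1+C_hT^\theta)\ge\big(1+(C_h+2)T^\theta\big)^2.
\]
This is false, since $T>0$. Hence $G\le0$, and the theorem follows from $\omega(r)\le r^\alpha$.
\end{proof}

\section{Perspective and conclusions}\label{S:perspective}

The Euclidean theory rests on two facts: a convex function has supporting hyperplanes, and the equation is unchanged when a thin section is made round by an affine map. Neither is available for a general matrix $A$. The argument above uses affine invariance only at the level of matrices, through $\det(J^TWJ)=(\det J)^2\det W$, and only on one chord. There the gradients at the two ends differ by a covector pointing along the chord. The vectors annihilated by that covector are the transverse ones, on which {\bf (A3w)} controls the second difference of $A$. The longitudinal direction is handled by the concavity of the profile. All remaining errors are no larger than the gap between the graph and its chord, and the pseudoconvex weight pays for them.

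Some restriction on the location of singularities is the most one can expect locally, in view of Pogorelov's examples. In $\R^{n+1}$, a set on which no strictly convex function has a local maximum has no extreme points in the sense of Theorem \ref{T:geometric}(c), and this is the familiar picture. Example \ref{E:ridge} shows that in a curved space such a set need not contain a geodesic. We have not estimated the size of $\Sigma$. Nor have we determined the best exponent: for $n\ge3$, Example \ref{E:exponent} fixes it only up to an absolute factor.

\appendix

\section{From bounded to H\"older second derivatives}\label{S:Schauder}

We recall the standard argument which completes Theorem \ref{T:main}(b). Suppose $\lambda=\Lambda$ and $u$ is $C^{1,1}$ on a ball. Then $A_0(x):=A(j_u(x))$ is Lipschitz, and $f_0:=(\lambda h(j_u))^{1/n}$ is positive and $C^\gamma$. At points of twice differentiability, Definition \ref{D:solution} gives $\det(D^2u-A_0)=f_0^n$. So $D^2u-A_0$ stays in a compact set of positive definite matrices.

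Let $F$ be the infimum of the tangent planes to $\det^{1/n}$ over a slightly larger compact set. It is concave and uniformly elliptic, and $F(D^2u-A_0(x))=f_0(x)$ almost everywhere. By Bony's maximum principle the equation also holds in the viscosity sense. The theorems of Evans--Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC} assert that solutions of such concave equations, with H\"older dependence on $x$, are locally $C^{2,\gamma'}$ for some $\gamma'>0$.

The quotients $(u(\cdot+e)-u)/|e|^\gamma$ now solve uniformly elliptic linear equations with H\"older coefficients and bounded right-hand sides. They are therefore locally bounded in $C^{1,s}$ for each $s<1$, which gives $u\in C^{2,\gamma''}$ for each $\gamma''<\gamma$. Choose $\gamma''>\gamma/2$ and linearize $F$ at a point $x_0$. Then $u$ solves a constant coefficient equation whose right-hand side differs from a constant by $O(|x-x_0|^\gamma)$. The pointwise Schauder estimate yields $u\in C^{2,\gamma}$.

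\section{Verification of the examples}\label{S:examples}

We write $\asymp$ for two-sided bounds with uniform constants.

\subsection{Example \ref{E:ridge}}
The Christoffel symbols with a $y$-index vanish, and $\Gamma^t=\vartheta^2$. For $k=1,2$,
\[
|\Gamma^k(V,V)|\le C\big(|t||V_x|^2+|V_x||V_t|\big).
\]
Put $r=|y|$, and split $\xi_y$ into radial and angular components $\xi_r$ and $\xi_\perp$. For $r>0$ and $x_1$ both small, differentiation of $u$ gives
\[
D^2u+\vartheta^2\asymp Q:=r^{3/2}\xi_1^2+\vartheta(\xi)^2+r^{-1/2}\xi_r^2+r^{-1}\xi_\perp^2,\qquad\det Q=1.
\]
Since $u=O(r)$ and $D_xu=O(r^{3/2})$, formula \eqref{geometric A} shows that $W[u]$ differs from $D^2u+\vartheta^2$ by at most
\[
Cr^{5/2}|\xi_x|^2+Cr^{3/2}|\xi_x||\xi_y|\le Cr\,Q.
\]
Thus $W[u]>0$ and $\det W[u]\asymp1$ off the ridge $\{y=0\}$. On the ridge, no $C^2$ function touches $u$ from above. One which touches from below has $D_x\psi=0$ and $D_x^2\psi\le0$. Then $W[\psi]\le0$ on the kernel of $\vartheta$ in the $x$-plane, so Definition \ref{D:solution}(ii) is vacuous.

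To check convexity, consider $F:=u-t$ along a unit speed geodesic. The coordinate $y$ is affine along it. If $y\equiv0$, then $F''=\vartheta(\dot x)^2\ge0$. Otherwise $y$ vanishes at most once, and there $F$ has a convex corner. Elsewhere, the geodesic equation, \eqref{geometric A} and $W[u]\ge0$ give $F''\ge-C(|F|+|F'|)$. On short intervals this inequality obeys the maximum principle, so $\{F\le0\}$ is locally convex.

A geodesic segment in the graph must lie in the ridge, since $W[u]>0$ elsewhere. It would then be a straight line in the $x$-plane with $\dot x_2+x_1\dot x_1\equiv0$. This forces $\dot x=0$.

\subsection{Example \ref{E:exponent}}
It suffices to treat $n=3$, since we may add half the squares of any further variables. Put
\[
c=\frac{1+3\kappa}4,\qquad a_1=\frac{1+\kappa}{2c}\in[\tfrac65,2],\qquad a_2=\frac{1-\kappa}{2c}\in[\tfrac25,2],
\]
so that $2(a_1-1)=a_2$. For $(\xi,y)\in\R\times\R^2$ let
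\[
s=|\xi|^{2c/\kappa},\qquad R=|y|^2+\tfrac16\,s\,(1-|y|^2/s)_+^3,\qquad
v=N|\xi|^{1+1/\kappa}-R^{a_1}+\epsilon\,\xi^2R^{a_2},
\]
with $R=|y|^2$ when $\xi=0$. Here $\epsilon$ is a small absolute constant and $N$ a large one. The function $v$ is $C^2$ away from the origin. We have $R\asymp\max\{|y|^2,s\}$, $D_y^2R\asymp I$ and $\xi^2=s^{a_1-a_2}\le CR^{a_1-a_2}$. For small $\epsilon$ it follows that
\[
-D_y^2v\asymp R^{a_1-1}I,\qquad\det(-D_y^2v)\asymp R^{a_2}.
\]

Where $|y|^2\ge s$, we have $R=|y|^2$ and $v_{\xi\xi}=N(1+\kappa)\kappa^{-2}s^{a_2}+2\epsilon R^{a_2}$. Where $|y|^2\le s$, the last two terms of $v$ have second $\xi$-derivative at most $C\kappa^{-2}s^{a_2}$ in absolute value. So for large $N$,
\[
R^{a_2}/C\le v_{\xi\xi}\le C\kappa^{-2}R^{a_2}.
\]

The partial Legendre transform $u(x,y):=\sup_\xi\,[x\xi-v(\xi,y)]$ is convex, because $v$ is concave in $y$. It is $C^1$. Away from the origin it is $C^2$, with positive definite Hessian and
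\[
\det D^2u=\det(-D_y^2v)/v_{\xi\xi}\in[\kappa^2/C,\,C].
\]
Since $u$ is differentiable at the origin, its Monge--Amp\`ere measure has no atom there. The bounds therefore hold on all of $\R^3$ in the sense of Aleksandrov, and hence in the sense of Definition \ref{D:solution}. Finally, $v(\xi,0)$ is a positive multiple of $|\xi|^{1+1/\kappa}$, so $u(x,0)$ is a positive multiple of $|x|^{1+\kappa}$.

\end{document}
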